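# The orbit equivalence problem for product odometers and IDPFT systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that orbit equivalence of product odometers is a complete analytic relation. Equivalently, no Borel condition on the eigenvalue lists decides whether two Araki–Woods (ITPFI) factors are isomorphic. The examples are of Krieger's type $III_0$. We deduce that, for every infinite countable amenable group, orbit equivalence of its sharply weak mixing IDPFT systems is not Borel.

## 0. Introduction

Throughout this paper, $\mathcal P$ denotes the Polish space of sequences $p=(p_n)_{n\ge1}$ of finite probability vectors with entries in $(0,1/2]$. Let $k_n$ be the length of $p_n$. The *product odometer* $\mathcal R_p$ is the tail equivalence relation on $\prod_n(\{1,\dots,k_n\},p_n)$. Its von Neumann algebra is the Araki–Woods, or ITPFI, factor $M_p=\bigotimes_n(M_{k_n}(\mathbb C),p_n)$.

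Outside type $III_0$, these objects are classified by their type [ArWo], [Kr]. In type $III_0$, Krieger's theorem converts the classification into the isomorphism problem for the associated flows. Connes and Woods [CoWo1] showed that the flows which occur are the approximately transitive (AT) ones. These results do not say how to decide from $p$ and $p'$ whether $M_p\cong M_{p'}$. Our purpose is to show that no Borel criterion for this exists.

**Theorem 0.1.** *The set*
$$\{(p,p')\in\mathcal P^2\mid \mathcal R_p\text{ and }\mathcal R_{p'}\text{ are orbit equivalent}\}=\{(p,p')\in\mathcal P^2\mid M_p\cong M_{p'}\}$$
*is complete analytic, and hence not Borel. More precisely, there is a continuous map $S\mapsto(p^0(S),p^1(S))$ from the space of trees to $\mathcal P^2$ such that both odometers are always of type $III_0$, and they are orbit equivalent if and only if $S$ has an infinite branch.*

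Woods [Wo] proved that isomorphism of ITPFI factors is not smooth. Sasyk and Törnquist [SaTö] proved that it is not classifiable by countable structures. Such results exclude simple complete invariants, but they leave room for an explicit test on pairs, like Kakutani's criterion for equivalence of product measures.

Foreman, Rudolph and Weiss [FoRuWe] excluded such a test for isomorphism of general ergodic transformations. Through Krieger's theorem, this excludes it for general systems of type $III_0$. On the other hand, they showed that isomorphism is Borel on the rank-one probability preserving transformations, which are the basic examples of AT systems. To our knowledge, the question for product odometers and ITPFI factors was open.

By [CoWo2], AT transformations are the tail boundaries of time dependent random walks on $\mathbb Z$. The proof of Theorem 0.1 gives the following.

**Corollary 0.2.** *The set of pairs of sequences of finitely supported probability measures on $\mathbb Z$ whose tail boundaries are isomorphic $\mathbb Z$-spaces is not Borel.*

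The second consequence concerns the IDPFT systems (infinite direct products of finite types) introduced in [DaLe]. Danilenko and Kosloff [DaKo] constructed sharply weak mixing Poisson suspensions and IDPFT systems of every Krieger's type for every infinite amenable group. Berendschot and Vaes [BeVa] then realized all Poisson flows as associated flows of Poisson suspensions. For IDPFT systems we realize all the flows of product odometers, and we show that the type $III_0$ systems admit no Borel classification.

**Corollary 0.3.** *Let $\Gamma$ be an infinite countable amenable group and let $T$ be its Bernoulli action on $(Y,\mu)=([0,1],\mathrm{Leb})^\Gamma$.*

*(i) For each $p\in\mathcal P$ there are probability measures $\kappa_n\sim\mu$ such that $(Y^{\mathbb N},\bigotimes_n\kappa_n,T^{\otimes\mathbb N})$ is a sharply weak mixing IDPFT system with the same associated flow as $\mathcal R_p$.*

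*(ii) No Borel condition on the densities $d\kappa_n/d\mu\in L^1(\mu)$ decides whether two such systems of type $III_0$ are orbit equivalent.*

The proof proceeds as follows. In Section 2 we attach to a tree two random walks on $G=\bigoplus\mathbb Z/2\mathbb Z$ and compute their tail boundaries. In Section 3 we show that an isomorphism of these boundaries must be a translation by an infinite vector. The vector has to satisfy parity equations at the vertices of a forest and a countable family of finiteness conditions, and together these produce a branch of the tree. Section 4 replaces $G$ by $\mathbb Z$. Sections 5 and 6 pass to odometers and to IDPFT systems.

The coding of branches by parities of involutions is inspired by [FoRuWe]. The twisting of parity equations on a graph resembles the construction in [CaFüIm]. The transformations of Section 4 are Rokhlin extensions in the sense of [LeLe].

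## 1. Preliminaries

**Trees.** A *tree* is a set of finite sequences of nonnegative integers that is closed under taking initial segments. With the product topology, the trees form a compact metrizable space. A tree is *ill-founded* if it has an infinite branch. The set of ill-founded trees is complete analytic [Ke, Theorem 27.1]. Hence, if it is the preimage of a set $\mathcal A$ under a continuous map, then $\mathcal A$ is not Borel. If moreover $\mathcal A$ is analytic, then $\mathcal A$ is complete analytic.

**Krieger's theorem.** Product odometers and orbit relations of amenable groups are amenable equivalence relations.

**Fact 1.1** ([Kr], [CoFeWe]). *Two ergodic amenable nonsingular equivalence relations on nonatomic standard spaces are orbit equivalent if and only if their von Neumann algebras are isomorphic. In type $III$, this holds if and only if their associated flows are isomorphic. The type is $III_0$ if and only if the associated flow is not transitive.*

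**Tail boundaries.** Let $A$ be $\mathbb R$ or a countable Abelian group, with its Haar measure. A *walk* on $A$ consists of a countable family of independent random *labels* $\omega_i$ and of *steps* $f_i(\omega_i)\in A$. Let $\Omega$ be the product of the label spaces. For a finite set $J$ of indices, let $\mathfrak T_J$ be the $\sigma$-algebra on $A\times\Omega$ generated by $a+\sum_{i\in J}f_i(\omega_i)$ and $(\omega_i)_{i\notin J}$.

**Definition 1.2.** The *tail boundary* of the walk is the nonsingular $A$-space defined by $\bigcap_J\mathfrak T_J$. The group $A$ acts by translations of the first coordinate.

Suppose that each label takes finitely many values, all with positive probability. Then $\bigcap_J\mathfrak T_J$ consists of the invariant sets of the following countable nonsingular equivalence relation:
$$(a,\omega)\sim(a',\omega')\iff \omega_i=\omega_i'\text{ for all but finitely many }i,\quad a'=a+\sum_i\big(f_i(\omega_i)-f_i(\omega'_i)\big).$$
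Invariant functions can therefore be computed on any *complete section*, that is, on any measurable set that meets almost every class.

**Fact 1.3** ([CoWo2]; see also [BeVa, §3.1]). *The tail boundary is an ergodic $A$-space. It depends only on the laws of the steps, and it is unchanged if constants are added to the steps. The associated flow of $\mathcal R_p$ is the tail boundary of the walk on $\mathbb R$ with steps $-\log p_n(\omega_n)$, where $\omega_n$ has law $p_n$.*

The opposite sign convention for associated flows reverses all of them and does not affect our results. We also use the uniqueness of the ergodic decomposition in the following form.

**Fact 1.4.** *Let a countable group act trivially on $W$ and $W'$, and nonsingularly and ergodically on $X$ and $X'$. If $W\times X\cong W'\times X'$, then $X\cong X'$.*

## 2. General construction

We write $\mathbb F=\mathbb Z/2\mathbb Z$.

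**A colored forest.** Let $V=\mathbb N\times\{0,1\}^{<\mathbb N}$. Join each $(j,s)\in V$ to $(j,s0)$ and to $(j,s1)$, and let $E$ be the set of edges. The graph is a union of infinitely many binary trees with roots $(j,\emptyset)$. Let $c_1\in\mathbb F^V$ be the indicator of the set of roots, and let $c_0=0$. For $v\in\mathbb F^E$, put
$$\partial v(u):=\sum_{e\ni u}v_e,\qquad u\in V.$$

Let $C=\mathbb N\times\mathbb Z_+$ be the set of *colors*. Given a tree $S$, we define $\chi=\chi_S:E\to C$ as follows. Let $(j,s)$ be the endpoint of $e$ that is farther from the root. Write $s$ uniquely as $0^{a_1}1\cdots0^{a_k}10^{b}$, where $k,a_i,b\ge0$. Set
$$\chi(e):=\begin{cases}(j,k)&\text{if }(a_1,\dots,a_k)\in S,\\ (j,0)&\text{otherwise.}\end{cases}$$
A family indexed by $E$ is called *$\chi$-finite* if it has only finitely many nonzero entries on the edges of each color.

**Lemma 2.1.** *(i) If $S$ is ill-founded, then there is a $\chi$-finite $v\in\mathbb F^E$ with $\partial v=c_1$.*

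*(ii) If there is a $\chi$-finite $v\in\mathbb F^E$ with $\partial v=c_1$ outside a finite subset of $V$, then $S$ is ill-founded.*

*Proof.* Consider an infinite ray starting at a root. If its binary word has finitely many 1's, its color is eventually constant. If the word is $0^{a_1}10^{a_2}1\cdots$, the ray uses each color finitely often exactly when $(a_1,a_2,\dots)$ is a branch of $S$.

For (i), take the ray coding a fixed branch in each component of the forest, and let $v$ be the indicator of the union of these rays.

For (ii), choose a component on which $\partial v=c_1$ everywhere. An odd number of edges of $\operatorname{supp}v$ meet the root, and an even number meet any other vertex. Hence $\operatorname{supp}v$ contains an infinite ray starting at the root. This ray uses each color finitely often, so it codes a branch of $S$. ∎

**Measures at the vertices.** Fix a bijection $r:V\to\{1,2,\dots\}$ and put $L_u:=2^{r(u)+1}$. Then $\sum_u2/L_u=1$. Let $D_u:=\mathbb F^{L_u^2}$, and let $\tau_u$ be the uniform distribution on the standard basis of $D_u$. For $0\le k\le3$, set
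$$\rho_{u,k}:=\frac1{L_u}\sum_{l=0}^{L_u-1}\tau_u^{*(2l+k)}.$$

**Lemma 2.2.** *(a) The coordinate sum of $\rho_{u,k}$-almost every vector equals $k$ mod $2$.*

*(b) If $k\equiv k'$ mod $2$, then $\|\rho_{u,k}-\rho_{u,k'}\|_1\le2/L_u$.*

*(c) Each coordinate equals $1$ with $\rho_{u,k}$-probability at most $3/L_u$.*

*Proof.* Claim (a) is clear. For (b), note that $\rho_{u,k+2}-\rho_{u,k}=L_u^{-1}(\tau_u^{*(2L_u+k)}-\tau_u^{*k})$. For (c), the vector is a sum of at most $2L_u+1$ random basis vectors, each of which hits the given coordinate with probability $L_u^{-2}$. ∎

**The actions.** Put
$$H:=\bigoplus_{e\in E}\mathbb F^2\oplus\bigoplus_{u\in V}D_u,\qquad K:=\bigoplus_{\alpha\in C}\mathbb F,\qquad G:=H\oplus K.$$
These groups do not depend on $S$. Let $\overline H$ and $\overline K$ be the corresponding compact direct products, and let $(\delta_\alpha)_{\alpha\in C}$ be the basis of $K$. We denote the coordinates of $x\in\overline H$ by $x_e=(b_e,b'_e)\in\mathbb F^2$ and $w_u\in D_u$. Let
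$$q(x_e):=b_eb_e'.$$

If $h\in\overline H$ and $(h_e)_{e\in E}$ is $\chi$-finite, we define $\varphi(h,x)\in\overline K$ by
$$\varphi(h,x)_\alpha:=\sum_{\chi(e)=\alpha}\big(q(x_e+h_e)+q(x_e)\big).$$
Each of these sums is finite, and
$$\varphi(h+h',x)=\varphi(h,x+h')+\varphi(h',x).\tag{2-1}$$
If $h\in H$, then $\varphi(h,x)\in K$. By (2-1), the formula
$$(h,k)\cdot(x,\zeta):=(x+h,\ \zeta+k+\varphi(h,x))\tag{2-2}$$
defines an action of $G$ on $\overline H\times\overline K$. It is free at every point.

Fix $\iota\in\{0,1\}$. We define a probability measure $m_\iota$ on $\overline H$ as follows. The coordinates $x_e$ are independent and uniform. Given all of them, the coordinates $w_u$ are independent, and $w_u$ has law $\rho_{u,k}$ with
$$k=\#\{e\ni u\mid b_e=1\}+c_\iota(u).$$
Here $c_\iota(u)$ is read as the integer $0$ or $1$. Roots have degree 2 and the other vertices have degree 3, so $k\le3$.

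Let $\widetilde m_\iota$ be a convex combination, with positive weights, of all the $H$-translates of $m_\iota$. Denote by $X_\iota(S)$ the nonsingular $G$-space $(\overline H\times\overline K,\ \widetilde m_\iota\otimes\mathrm{Haar})$ with the action (2-2).

**The walks.** Consider the walk on $G$ with the following independent steps, indexed by $E\sqcup V\sqcup C$.

- For an edge $e=\{u,u'\}$, the label consists of a uniform $x_e=(b_e,b_e')\in\mathbb F^2$ and two vectors $w_{e,u}$, $w_{e,u'}$ with laws $\tau_u$, $\tau_{u'}$. These three are independent. The step is
$$x_e+b_e\,(w_{e,u}+w_{e,u'})+q(x_e)\,\delta_{\chi(e)}.$$
- For a vertex $u$, the label and the step are a vector $w_u'\in D_u$ with law $\rho_{u,c_\iota(u)}$.
- For a color $\alpha$, the label is a uniform $\theta_\alpha\in\mathbb F$, and the step is $\theta_\alpha\delta_\alpha$.

**Proposition 2.3.** *The tail boundary of this walk is $X_\iota(S)$. In particular, $X_\iota(S)$ is ergodic, and $H$ acts ergodically on $(\overline H,\widetilde m_\iota)$.*

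*Proof.* Let $J$ be a finite set of indices. Let $x^J(\omega)\in\overline H$ be the sum of the $H$-components of the steps outside $J$. It is well defined because each coordinate receives at most four contributions. Let $\theta^J(\omega)\in\overline K$ be the vector $(\theta_\alpha)_\alpha$ with the entries $\alpha\in J$ replaced by $0$. Put $\xi^J:=(x^J,\theta^J)$ and $\xi:=\xi^\emptyset$. The law of $\xi$ is $m_\iota\otimes\mathrm{Haar}$.

For $i\in J$ we have $f_i(\omega_i)\cdot\xi^J(\omega)=\xi^{J\setminus\{i\}}(\omega)$. This is clear for vertices and colors. If $i=e$ is an edge, the $e$-coordinate of $x^J$ is zero. So the term $\varphi$ in (2-2) equals $q(x_e)\delta_{\chi(e)}$, and it cancels the $K$-component of the step. Hence
$$\xi(\omega)=\Big(\sum_{i\in J}f_i(\omega_i)\Big)\cdot\xi^J(\omega).$$

Define $\Theta(g,\omega):=g\cdot\xi(\omega)$. This map is $G$-equivariant and sends the measure class of $G\times\Omega$ to that of $X_\iota(S)$. The action is free and $\xi^J$ depends only on the labels outside $J$. Therefore, *if $\omega$ and $\omega'$ differ in finitely many labels, then*
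$$(g,\omega)\sim(g',\omega')\iff\Theta(g,\omega)=\Theta(g',\omega').\tag{2-3}$$
In particular, $\Theta$ is constant on the classes of $\sim$. It remains to show that every bounded invariant Borel function $F$ is a function of $\Theta$.

The variables $x_e$ and $\theta_\alpha$ can be read from $\xi$. The rest of $\omega$ consists of the tuples $\big(w'_u,(w_{e,u})_{e\ni u}\big)$, $u\in V$. Under the conditional law $P_\xi$ of $\omega$ given $\xi$, these tuples are independent. The law of the $u$-th tuple depends only on the coordinates $w_u$ and $(b_e)_{e\ni u}$ of $\xi$. By (2-3) and Kolmogorov's zero-one law, $F(g,\cdot)$ is $P_\xi$-almost surely constant. Call this constant $F(g,\xi)$.

Suppose that $g\cdot\xi=g'\cdot\xi'$. Then $\xi$ and $\xi'$ differ in finitely many coordinates. So $P_\xi$ and $P_{\xi'}$ have a coupling under which $\omega$ and $\omega'$ differ in finitely many labels. By (2-3), $F(g,\xi)=F(g',\xi')$. Thus $F$ factors through $\Theta$. Ergodicity follows from Fact 1.3. ∎

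## 3. Isomorphism of the two boundaries

Our purpose in this section is to prove the following theorem.

**Theorem 3.1.** *The $G$-spaces $X_0(S)$ and $X_1(S)$ are isomorphic if and only if $S$ is ill-founded.*

*Proof.* For $z\in\overline H$ and a measure $m$ on $\overline H$, we write $z_*m$ for the translate of $m$ by $z$.

*Step 1. A branch gives an isomorphism.* Take $v$ as in Lemma 2.1(i). Let $z\in\overline H$ have edge coordinates $(v_e,0)$ and zero vertex coordinates. Under both $z_*m_0$ and $m_1$, the $x_e$ are independent and uniform, and the $w_u$ are conditionally independent. The conditional laws of $w_u$ are $\rho_{u,k}$ and $\rho_{u,k'}$ respectively, where
$$k=\#\{e\ni u\mid b_e+v_e=1\},\qquad k'=\#\{e\ni u\mid b_e=1\}+c_1(u).$$
Since $\partial v=c_1$, we have $k\equiv k'$ mod $2$. By Lemma 2.2(b),
$$\|z_*m_0-m_1\|_1\le\sum_u2/L_u=1<2.$$
So $z_*\widetilde m_0$ and $\widetilde m_1$ are not mutually singular. Both are quasi-invariant and ergodic under $H$, hence they are equivalent.

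As $v$ is $\chi$-finite, the map
$$\Phi(x,\zeta):=(x+z,\ \zeta+\varphi(z,x))$$
is well defined. It is a bijection that preserves the Haar measure on the fibers, and it commutes with $G$ by (2-1). Thus it is an isomorphism of $X_0(S)$ onto $X_1(S)$.

In the remaining steps, $\Phi:X_0(S)\to X_1(S)$ is an arbitrary isomorphism.

*Step 2. $\Phi$ covers a translation.* Since $K$ is dense in $\overline K$, the $K$-invariant functions on either space are the functions of $x$. Hence $\Phi$ covers an isomorphism $\Phi_0:(\overline H,\widetilde m_0)\to(\overline H,\widetilde m_1)$ that commutes with the translations by $H$. The map $x\mapsto\Phi_0(x)-x$ is $H$-invariant, so it is a constant $z\in\overline H$.

It follows that $z_*\widetilde m_0\sim\widetilde m_1$. After composing $\Phi$ with an element of $H$, we may assume that
$$z_*m_0\text{ and }m_1\text{ are not mutually singular.}\tag{3-1}$$
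Denote the edge coordinates of $z$ by $(v_e,v'_e)$ and its vertex coordinates by $z_u$.

*Step 3. The parity equations.* Suppose that $z_u\ne0$ for infinitely many $u$. For each such $u$, choose a coordinate $j_u$ with $z_u(j_u)=1$. By Lemma 2.2(c) and the Borel–Cantelli lemma, $w_u(j_u)=0$ for all but finitely many of these $u$, almost surely under $m_0$ and under $m_1$. So under $z_*m_0$ we have $w_u(j_u)=1$ for all but finitely many of them. This contradicts (3-1). Thus $z_u=0$ outside a finite set.

By Lemma 2.2(a), $m_\iota$-almost surely
$$\sum_jw_u(j)+\sum_{e\ni u}b_e=c_\iota(u)\quad\text{in }\mathbb F.$$
If $z_u=0$, the left-hand side equals $\partial v(u)$ almost surely under $z_*m_0$. By (3-1), $\partial v=c_1$ outside a finite set.

*Step 4. The finiteness conditions.* Fix a color $\alpha$ and put $F(x,\zeta):=(-1)^{\zeta_\alpha}$. The product $F\cdot(F\circ\Phi)$ is $K$-invariant, so it is a function $\psi(x)\in\{\pm1\}$.

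For an edge $e$ of color $\alpha$, let $\eta_e\in H$ have $e$-coordinate $(0,1)$ and all other coordinates zero. Then $\varphi(\eta_e,x)=b_e\delta_\alpha$. Hence $\eta_e$ multiplies $F$ by $(-1)^{b_e}$. Since $\Phi$ commutes with $\eta_e$ and covers the translation by $z$, it follows that $\eta_e$ multiplies $F\circ\Phi$ by $(-1)^{b_e+v_e}$. Therefore
$$\psi(x+\eta_e)=(-1)^{v_e}\psi(x).\tag{3-2}$$

The translation by $\eta_e$ preserves $m_0$. It also fixes any given cylinder function for all but finitely many $e$. Consequently $\int|\psi(x+\eta_e)-\psi(x)|\,dm_0(x)\to0$ as $e$ leaves every finite set. By (3-2), $v_e=0$ for all but finitely many edges of color $\alpha$.

Thus $v$ is $\chi$-finite. By Step 3 and Lemma 2.1(ii), $S$ is ill-founded. ∎

## 4. From walks on $G$ to walks on $\mathbb Z$

Enumerate a basis $\varepsilon_1,\varepsilon_2,\dots$ of $G$ over $\mathbb F$. Fix positive integers $d_1<d_2<\cdots$, and let $G_n$ be the span of $\varepsilon_1,\dots,\varepsilon_{d_n}$. For a sequence $\mu=(\mu_n)_n$ of probability measures on a group, $B(\mu)$ denotes the tail boundary of the walk with these step laws.

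**Theorem 4.1.** *To each sequence $\mu$ of probability measures on $G$ with $\operatorname{supp}\mu_n\subset G_n$, one can assign a sequence $\lambda$ of finitely supported probability measures on the positive integers, with the following properties.*

*(i) $\lambda_n$ depends only on $n$ and $\mu_n$, and it is rational if $\mu_n$ is rational.*

*(ii) If $B(\mu)$ is nonatomic, then so is $B(\lambda)$.*

*(iii) $B(\lambda)\cong B(\lambda')$ as $\mathbb Z$-spaces if and only if $B(\mu)\cong B(\mu')$ as $G$-spaces.*

*Proof.* Put $N_n:=2^{n+1}d_n$ and
$$Q_n:=\{1,\dots,N_n\}^{d_n},\qquad Q_n^\circ:=\{2,\dots,N_n\}^{d_n}.$$
Then $\sum_n(1-\#Q_n^\circ/\#Q_n)<\infty$. Let $\pi:\mathbb Z^{d_n}\to G_n$ be reduction mod 2, and let $s_n:G_n\to\{0,1\}^{d_n}$ be its section.

Order the pairs $(n,i)$, $1\le i\le d_n$, lexicographically. Define integers $t_{n,i}$ as follows: $t_{1,1}=1$, and the term after $t_{n,i}$ is $N_nt_{n,i}$. For $a\in\mathbb Z^{d_n}$, write $\langle a\rangle_n:=\sum_ia_it_{n,i}$. If $y\ne y'$ in $\prod_nQ_n$ differ in finitely many coordinates, then
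$$\sum_n\langle y_n-y'_n\rangle_n\ne0,\tag{4-1}$$
as one sees by looking at the first digit where they differ.

Let $a_n$ be uniform in $Q_n$, and let $g_n$ be independent of $a_n$ with law $\mu_n$. We define $\lambda_n$ to be the law of
$$\langle a_n\rangle_n+\big\langle s_{n+1}(g_n+\pi(a_n))\big\rangle_{n+1}.\tag{4-2}$$
Property (i) is clear.

*Step 1. A walk on $\mathbb Z\times G$.* Let $\Omega=\prod_n(Q_n\times\operatorname{supp}\mu_n)$ be the label space of (4-2). Consider a second walk with the same label space. We write its labels as $(y_n,g_n)$, and its steps are
$$\big(\langle y_n\rangle_n,\ g_n+\pi(y_n)\big)\in\mathbb Z\times G.$$
Let $\widehat B$ be its tail boundary. We claim that $B(\lambda)\cong\widehat B$ as $\mathbb Z$-spaces.

Given labels $(a_n,g_n)_n$, set
$$o_1:=0,\qquad o_{n+1}:=g_n+\pi(a_n),\qquad y_n:=a_n+s_n(o_n).$$
Let $\Omega^\circ$ be the set where $y_n\in Q_n^\circ$ for all $n$. For every value of $o_n$, the set $Q_n^\circ-s_n(o_n)$ is contained in $Q_n$. Hence $(a_n,g_n)_n\mapsto(y_n,g_n)_n$ is a measure preserving bijection of $\Omega^\circ$ onto
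$$\Omega^{\circ\circ}:=\prod_n(Q_n^\circ\times\operatorname{supp}\mu_n).$$
These sets have positive measure. By induction,
$$o_{m+1}=\sum_{n\le m}\big(g_n+\pi(y_n)\big),$$
and the sum of the first $m$ steps (4-2) equals
$$\sum_{n\le m}\langle y_n\rangle_n+\langle s_{m+1}(o_{m+1})\rangle_{m+1}.$$

Two sequences $(a_n,g_n)_n$ agree eventually if and only if the corresponding sequences $(y_n,g_n,o_n)_n$ agree eventually. The last two formulas then show that our bijection identifies the relation $\sim$ of the first walk on $\mathbb Z\times\Omega^\circ$ with the relation $\sim$ of the second walk on $\mathbb Z\times\{0\}\times\Omega^{\circ\circ}$. Both sets are $\mathbb Z$-invariant, so it suffices to check that they are complete sections.

For the first set, this follows from the ergodicity of the tail relation on $\Omega$. For the second, the Borel–Cantelli lemma gives $y_n\in Q_n^\circ$ for all large $n$, almost surely. Changing finitely many labels, we pass to an equivalent point whose labels lie in $\Omega^{\circ\circ}$. Its $G$-coordinate belongs to some $G_m=\pi(Q_m^\circ)$. A further change of $y_m$ inside $Q_m^\circ$ makes this coordinate zero. The claim is proved.

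*Step 2. The structure of $\widehat B$.* The relation of the second walk is generated by changes of the $g_n$ and changes of the $y_n$. We first take the functions invariant under changes of the $g_n$. This shows that $L^\infty(\widehat B)$ is the algebra of functions on $\mathbb Z\times\prod_nQ_n\times B(\mu)$ that are invariant under the moves
$$(t,y,x)\mapsto\Big(t+\sum_n\langle y_n-y_n'\rangle_n,\ \ y',\ \ \Big(\sum_n\pi(y_n-y'_n)\Big)\cdot x\Big),\tag{4-3}$$
where $y'$ differs from $y$ in finitely many coordinates. The group $\mathbb Z$ acts on $t$, and $G$ acts on $x$. This description depends only on the $G$-space $B(\mu)$, which proves the "if" part of (iii).

Consider the relation that (4-3) induces on $\mathbb Z\times\prod_nQ_n$. By (4-1), the points of one class have distinct $\mathbb Z$-coordinates. Let $W$ be the Borel set of points whose $\mathbb Z$-coordinate comes first in their class for the ordering $0,1,-1,2,-2,\dots$. Then $W\times B(\mu)$ meets every class of (4-3) exactly once. Hence
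$$\widehat B\cong W\times B(\mu)\quad\text{as $G$-spaces, with $G$ acting trivially on $W$.}\tag{4-4}$$
This proves (ii).

*Step 3. The $\mathbb Z$-action on $\widehat B$ determines the $G$-action.* Fix $i$. For $n$ with $d_n\ge i$, let $R_n$ be the transformation of $\Omega$ that increases the $i$-th digit of $y_n$ by $1$, cyclically. It preserves the measure and changes only the $n$-th label.

Let $F$ be a bounded invariant function for the second walk, and let $\gamma\in\mathbb Z\times G$. Unless the $i$-th digit of $y_n$ equals $N_n$, we have
$$F\big(\gamma+(t_{n,i},\varepsilon_i),\omega\big)=F(\gamma,R_n\omega).$$
The exceptional set has measure $1/N_n$, and $F(\gamma,R_n\,\cdot)\to F(\gamma,\cdot)$ in $L^1(\Omega)$. Thus $F\circ(t_{n,i},\varepsilon_i)\to F$ in measure. Applying this to $F\circ(0,\varepsilon_i)$, we obtain
$$F\circ(t_{n,i},0)\to F\circ(0,\varepsilon_i)\quad\text{in measure as }n\to\infty.$$

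The integers $t_{n,i}$ do not depend on $\mu$, and nonsingular isomorphisms preserve convergence in measure. So every isomorphism of $\mathbb Z$-spaces $\widehat B\to\widehat B'$ commutes with $G$. By (4-4) and Fact 1.4, $B(\mu)\cong B(\mu')$. ∎

## 5. Product odometers

*Proof of Corollary 0.2.* Enumerate $E\sqcup V\sqcup C$. Let $\mu^\iota(S)$ be the sequence of step laws of the walk from Section 2. Each $\mu_n^\iota(S)$ is rational and finitely supported, and it depends only on whether one specific finite sequence belongs to $S$. We can therefore choose $(d_n)$ so that $\operatorname{supp}\mu_n^\iota(S)\subset G_n$ for all $S$, $\iota$ and $n$.

Let $\lambda^\iota(S)$ be the sequence given by Theorem 4.1. Each of its terms is a locally constant function of $S$. By Proposition 2.3 and Theorems 3.1 and 4.1,
$$B(\lambda^0(S))\cong B(\lambda^1(S))\iff S\text{ is ill-founded}.\tag{5-1}$$
The corollary follows. ∎

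*Proof of Theorem 0.1.* The two sets in the statement coincide by Fact 1.1. Identify each product space with $[0,1]$ through the lexicographic order. This realizes the odometers as a Borel family of nonsingular transformations of $[0,1]$. Orbit equivalence is expressed by the existence of a nonsingular transformation satisfying a Borel condition, so it is analytic.

Let $\lambda=\lambda^\iota(S)$, and let $l_n$ be the least common denominator of the weights of $\lambda_n$. Define a vector $p_n$ that has, for each $k\in\operatorname{supp}\lambda_n$, exactly $2^kl_n\lambda_n(k)$ entries equal to $2^{-k}/l_n$. Its entries sum to $1$ and do not exceed $1/2$. We obtain $p^\iota(S)=(p_n)_n\in\mathcal P$, and each $p_n$ is a locally constant function of $S$.

Under $p_n$, the step $-\log p_n$ is distributed as $k\log2+\log l_n$, where $k$ has law $\lambda_n$. By Fact 1.3, the associated flow of $\mathcal R_{p^\iota(S)}$ is the suspension of $B(\lambda)$ under the constant function $\log2$. The space $X_\iota(S)$ is nonatomic, so $B(\lambda)$ is nonatomic by Theorem 4.1(ii). Hence the flow is not transitive, and the odometer is of type $III_0$.

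The time $\log2$ map of this flow acts on $[0,\log2)\times B(\lambda)$ through the second coordinate only. By Fact 1.4, the two flows for $\iota=0,1$ are isomorphic if and only if $B(\lambda^0(S))\cong B(\lambda^1(S))$. It remains to apply (5-1) and Fact 1.1. ∎

## 6. IDPFT systems

Let $\Gamma$, $T$ and $(Y,\mu)$ be as in Corollary 0.3. An ergodic nonsingular action is *sharply weak mixing* if its product with any conservative ergodic action is ergodic whenever this product is conservative. Since $T$ is mixing, the following is a special case of [DaKo, Fact 1.2 and Proposition 1.3].

**Fact 6.1.** *Let $\kappa_n\sim\mu$ be probability measures such that $T^{\otimes\mathbb N}$ is nonsingular and conservative on $(Y^{\mathbb N},\bigotimes_n\kappa_n)$. Then it is sharply weak mixing. Its associated flow coincides with that of the coordinatewise action of $\bigoplus_n\Gamma$.*

*Proof of Corollary 0.3.* Enumerate $\Gamma=\{\gamma_1,\gamma_2,\dots\}$ and fix a left Følner sequence. Given $p\in\mathcal P$, put
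$$\beta_n:=\prod_{j\le n}\frac{\max p_j}{\min p_j},\qquad \Gamma_n:=\{\gamma_i\mid i\le n\beta_n\},\qquad\Gamma_0:=\emptyset.$$
The finite sets $\Gamma_n$ increase to $\Gamma$. Let $F_n$ be the first set of the Følner sequence such that
$$\sum_{\gamma\in\Gamma_{n-1}}\frac{\#(\gamma F_n\triangle F_n)}{\#F_n}\le\frac{2^{-n}}{k_n}.$$

The function $U_n(y):=\min_{h\in F_n}y_h$ has a continuous distribution, and
$$\mu(U_n\circ T_\gamma\ne U_n)\le\#(\gamma F_n\triangle F_n)/\#F_n.$$
Partition $Y$ into $k_n$ sets of equal measure according to the quantiles of $U_n$. Let $f_n$ equal $k_np_n(i)$ on the $i$-th set, and put $\kappa_n:=f_n\mu$. Since $f_n\le k_n$,
$$\kappa_n\big(f_n\circ T_\gamma\ne f_n\text{ for some }\gamma\in\Gamma_{n-1}\big)\le2^{-n}.\tag{6-1}$$

For $\gamma\in\Gamma_{n-1}$, (6-1) gives $1-\int\sqrt{f_n\circ T_\gamma/f_n}\,d\kappa_n\le2^{-n}$. By Kakutani's theorem, $T^{\otimes\mathbb N}$ is nonsingular, with Radon–Nikodym derivatives
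$$\Delta_\gamma(y)=\prod_j\frac{f_j(T_\gamma y_j)}{f_j(y_j)}.$$
By (6-1) and the Borel–Cantelli lemma, for almost every $y$ and all large $n$, the factors with $j>n$ equal $1$ for every $\gamma\in\Gamma_n$. Hence $\Delta_\gamma(y)\ge\beta_n^{-1}$ for $\gamma\in\Gamma_n$, and
$$\sum_{\gamma\in\Gamma}\Delta_\gamma(y)\ge\#\Gamma_n/\beta_n\ge n-1.$$
So the series diverges almost everywhere. The action is conservative, and Fact 6.1 applies.

In the Maharam extension of $\bigoplus_n\Gamma$, the subgroup $\Gamma^m$ preserves $t-\sum_{n\le m}\log f_n(y_n)$ and the coordinates $y_n$ with $n>m$. It acts ergodically on $Y^m$, so these quantities generate its invariant $\sigma$-algebra. The associated flow is therefore the tail boundary of the walk with steps $-\log f_n(y_n)$. Under $\kappa_n$, this step is distributed as $-\log p_n-\log k_n$. Now (i) follows from Fact 1.3.

The density $f_n$ depends only on $p_1,\dots,p_n$. For $p=p^\iota(S)$, it is thus a locally constant function of $S$. By (i), Theorem 0.1 and Fact 1.1, the two resulting IDPFT systems are of type $III_0$, and they are orbit equivalent if and only if $S$ is ill-founded. This proves (ii). ∎

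**Remark 6.2.** The lengths $k_n$ in our examples are unbounded, and the edge steps involving $q$ are not compound Poisson. We do not know whether isomorphism is Borel for ITPFI$_2$ factors, that is, when $k_n=2$ for all $n$. Nor do we know whether it is Borel for the Poisson flows of [BeVa].
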